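\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \PP {\mathbb P}
\def \cN {\mathcal N}
\def \dv {\,{\rm div}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{A dimension-free smoothing theorem for convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that averaging over an isotropic convex body in $\RR^n$ gains $s$ derivatives in $L^p$, for every $s<1$ and every $1<p<\infty$, with a constant independent of the body and of $n$. No exponent $s>1$ is possible. The same holds for log-concave measures. It follows that the averages over the dilates of any centered convex body satisfy dimension-free jump and variation inequalities for all $1<p<\infty$.
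\end{abstract}

\section{Introduction}

Let $\mu$ be a probability measure on $\RR^n$ with a log-concave density, for instance the uniform measure on a convex body. We call $\mu$ centered if its barycenter is the origin, and isotropic if in addition its covariance matrix is the identity. We write $\gamma_t$ for the centered Gaussian density with covariance $tI$, and $P_tf=\gamma_t*f$.

The isotropic constant and the slicing problem come from Bourgain's study of averages over convex bodies \cite{Bo1}. The link is the estimate
\begin{equation}
|\hat\mu(\xi)|\le C/|\xi| \label{decay}
\end{equation}
for isotropic $\mu$, which follows from a bound on hyperplane sections. It says that convolution with $\mu$ gains one derivative in $L^2$, in all dimensions at once. The slicing problem, whose isomorphic form was studied in \cite{K}, has now been solved, and so has the stronger conjecture of Kannan, Lov\'asz and Simonovits (see \cite{BKL}). Here we return to the analytic question behind it.

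\begin{question}
For which $s>0$ and $p$ is there a constant $C_{p,s}$ such that
\begin{equation}
\|(-\Delta)^{s/2}(\mu*f)\|_p\le C_{p,s}\|f\|_p \label{main}
\end{equation}
for every $n$, every isotropic log-concave $\mu$ on $\RR^n$ and every $f\in L^p(\RR^n)$?
\end{question}

The interval shows that $s\le1$ is necessary. No $s>0$ works for $p=1$ or $p=\infty$, since for fixed $t$ the measures $\mu$ and $\mu*\gamma_t$ are almost mutually singular when $\mu$ is uniform on a cube of high dimension. Interpolation with (\ref{decay}) gives $s<2/\max\{p,p'\}$. This restriction is responsible for the range $p>3/2$ in the maximal inequality of Bourgain \cite{Bo2} and Carbery \cite{C}. It is also responsible for the range $3/2<p<4$ in the variation and jump inequalities of Bourgain, Mirek, Stein and Wr\'obel \cite{BMSW} and of Mirek, Stein and Zorin-Kranich \cite{MSZ2}.

M\"uller \cite{Mu} reached all $s<1$, with a constant that depends on the largest hyperplane projection of the body in isotropic position. This parameter is of order $\sqrt n$ for the cube, which Bourgain \cite{Bo3} treated much later using its product structure. See \cite{DGM} for a survey and \cite{So} for products of balls. We know of no earlier improvement on interpolation for general bodies. Our main result answers the question, except for the endpoint $s=1$.

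\begin{theorem} \label{thm_main}
Let $1<p<\infty$ and $0<s<1$. Then (\ref{main}) holds with a constant depending only on $p$ and $s$. Moreover, for all $t>0$,
$$ \|\mu*f-P_t(\mu*f)\|_p\le C_{p,s}\,t^{s/2}\|f\|_p. $$
\end{theorem}

No symmetry is assumed. The theorem also applies to isotropic bodies of volume one, as in \cite{K}, because isotropic constants are bounded from below.

Put $A_rf(x)=\int f(x-rz)\,d\mu(z)$. For a function $F$ on $(0,\infty)$ consider all sequences $a_1<b_1\le a_2<b_2\le\dots$ Let $J_\lambda(F)$ be the largest possible number of indices with $|F(b_i)-F(a_i)|>\lambda$, and let $V_\rho(F)$ be the supremum of $(\sum|F(b_i)-F(a_i)|^\rho)^{1/\rho}$. In Section \ref{sec_cons} we deduce the following.

\begin{theorem} \label{thm_jump}
Let $\mu$ be a centered log-concave probability measure on $\RR^n$, let $1<p<\infty$ and $\rho>2$. For $f\in C_c^\infty(\RR^n)$,
$$ \sup_{\lambda>0}\big\|\lambda J_\lambda(r\mapsto A_rf)^{1/2}\big\|_p\le C_p\|f\|_p,
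\qquad \|V_\rho(r\mapsto A_rf)\|_p\le C_{p,\rho}\|f\|_p. $$
The constants depend neither on $n$ nor on $\mu$.
\end{theorem}

The second inequality contains the corresponding bound for $\sup_r|A_rf|$. Apart from classical tools, the proofs rely on one deep result.

\begin{theorem}[KLS theorem; {\cite[Theorem 1.1]{BKL}}, see also \cite{BaK}] \label{KLS}
There is a universal $C$ such that ${\rm Var}_\mu(f)\le C\int|\nabla f|^2d\mu$ for every isotropic log-concave $\mu$ and every locally Lipschitz $f$.
\end{theorem}

M\"uller's parameter is bounded when typical chords in every fixed direction are long. In general they are not. We therefore decompose $\mu$ into Gaussian windows, as in Eldan's stochastic localization \cite{E,KP}. In Sections \ref{sec_chords} and \ref{sec_proj} we find in each window a subspace near whose directions there are long chords. Section \ref{sec_layer} proves a maximal inequality for the thin layers in which these chords become short. Section \ref{sec_proof} reduces Theorem \ref{thm_main} to that inequality.

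\medskip
Throughout, $c,C$ denote positive universal constants. We write $a\lesssim b$ if $a\le C'b$, where $C'$ may depend on the exponents $p,q,s,\eta$ and on auxiliary exponents and integers such as $k,l,m$, but on nothing else. Norms of tensors are Hilbert--Schmidt norms. For an orthogonal projection $E$, the operator $P_t^E$ has multiplier $e^{-t|E\xi|^2/2}$.

\section{Chords of log-concave functions} \label{sec_chords}

Until Section \ref{sec_cons}, $\mu$ is isotropic and log-concave. Let $(Y_t)$ be a Brownian motion with initial law $\mu$, and let $p_t=e^{-V_t}$ be the density of $Y_t$. Then $0\le\nabla^2V_t\le I/t$. For $t<T$, the density of $Y_t$ given $Y_T=y$ is
$$ \pi^y_{t,T}(x)=e^{-W^y_{t,T}(x)}=p_t(x)\gamma_{T-t}(y-x)/p_T(y). $$
If $2t\le T$ then $I/T\le\nabla^2W^y_{t,T}\le2I/t$. By the lower bound, $\pi^y_{t,T}$ satisfies the Poincar\'e, Gaussian concentration and Talagrand inequalities with the constants of $\gamma_T$ (see \cite{BGL}). Its Fisher information matrix is
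$$ J^y_{t,T}=\int\nabla W\otimes\nabla W\,d\pi=\int\nabla^2W\,d\pi,\qquad W=W^y_{t,T},\ \pi=\pi^y_{t,T}. $$

Write $D_hW(x)=W(x+h)+W(x-h)-2W(x)$. We think of the segment $[x-h,x+h]$ as a chord when $D_hW(x)$ is bounded. If $0\le\nabla^2W\le KI$, then
\begin{align}
D_{h/2}W(x)&\le\tfrac12D_{h'}W(x)+\tfrac12K|h-h'|^2, \label{turn}\\
D_{h/2}W(x')&\le\tfrac12D_hW(x)+K|x-x'|^2. \label{move}
\end{align}
Indeed, $x\pm h/2$ is the midpoint of $x\pm h'$ and $x\pm(h-h')$, while $x'\pm h/2$ is the midpoint of $x\pm h$ and $2x'-x$. Convexity also gives
\begin{equation}
\pm\partial_hW(x)\le D_hW(x)+[W(x)-W(x\mp h)]. \label{slope}
\end{equation}
If $e^{-W}$ is a probability density, the exponential of the bracket has mean one. Hence, for all $l\ge1$,
\begin{equation}
\int_{\{D_hW\le2\}}|\partial_hW|^le^{-W}\lesssim1. \label{score}
\end{equation}
In particular, if $\nabla^2W\le2I/t$, then
\begin{equation}
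\int|\sqrt t\,\partial_vW|^le^{-W}\lesssim1\qquad(|v|\le1). \label{trivial}
\end{equation}

Our first lemma passes from a chord of $V_u$ to chords of $V_t$.

\begin{lemma} \label{lem_PL}
Let $0<t<u$ and $h\in\RR^n$. Put $\Gamma(x)=\inf_{h'}\{D_{h'}V_t(x)+|h'-h|^2/(u-t)\}$. Then for every $z$,
$$ \int e^{-\Gamma/2}d\pi^z_{t,u}\ge e^{-D_hV_u(z)/2}. $$
\end{lemma}

\emph{Proof:} Let $f_\pm(x)=p_t(x)\gamma_{u-t}(z\pm h-x)$, so that $\int f_\pm=p_u(z\pm h)$. We have
$$ \sup_{h'}\sqrt{f_+(x+h')f_-(x-h')}=p_t(x)\gamma_{u-t}(z-x)e^{-\Gamma(x)/2}. $$
Apply the Pr\'ekopa--Leindler inequality. \hfill$\square$

\begin{lemma} \label{lem_var}
If $2t\le u$ and $D_hV_u(z)\le2$, then the variance of $\partial_hV_t$ under $\pi^z_{t,u}$ is at most $C(u/t)^2$.
\end{lemma}

\emph{Proof:} By Lemma \ref{lem_PL}, the set $\mathcal A=\{\Gamma<4\}$ has measure at least $e^{-1}-e^{-2}$. By (\ref{turn}), $D_{h/2}V_t\le Cu/t$ on $\mathcal A$. With $b=h/4$, (\ref{move}) gives $D_bV_t(x)\le Cu/t+{\rm dist}(x,\mathcal A)^2/t$. Gaussian concentration shows that $\int(D_bV_t)^2d\pi^z_{t,u}\le C(u/t)^2$. By (\ref{slope}),
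$$ \pm(\partial_bV_t(x)-\partial_bV_u(z))\le D_bV_t(x)+[V_t(x)-V_t(x\mp b)\mp\partial_bV_u(z)]. $$
The exponential of the bracket has mean $e^{\mp\partial_bV_u(z)}p_u(z\mp b)/p_u(z)$, which is at most one since $V_u$ is convex. The lemma follows. \hfill$\square$

\medskip
We now allow the direction of a chord to vary. Given a positive log-concave density $\pi=e^{-W}$, a vector $v$ and $\alpha>0$, set
\begin{equation}
\psi(d,x)=\max_{|w-v|\le\alpha}e^{-D_{dw}W(x)/2},\qquad F(d,x)=\pi(x)\psi(d,x)\qquad(d\ge0). \label{psi}
\end{equation}
Thus $F(d,x)$ is the maximum of $\sqrt{\pi(x+h)\pi(x-h)}$ under the convex constraint $|h-dv|\le\alpha d$. Consequently $F$ is log-concave jointly in $(d,x)$. Also $F\le\pi=F(0,\cdot)$.

The next proposition says that a direction which is good in one window, at one scale, remains good in nearby windows at all finer scales.

\begin{proposition} \label{prop_prop}
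Let $0<2t\le u\le T/2$, $0<\alpha\le1$ and $|v|\le1$. Assume that $u\langle J^{y_0}_{u,T}v,v\rangle\le\alpha^2/4$. Let $y\in\RR^n$, $\pi=e^{-W}=\pi^y_{t,T}$, $H=1+|y-y_0|^2/T$ and $d_0=\sqrt u/\alpha$. Then:
\begin{enumerate}
\item[(i)] $\int\psi(d,\cdot)\,d\pi\ge\exp(-CHd/d_0)$ for $0\le d\le d_0$.
\item[(ii)] $\pi\{D_hW>2\}\le CH\sqrt{t/u}$, where $h=\sqrt t\,v/(2\alpha)$.
\item[(iii)] $\int|\sqrt t\,\partial_vW|^ld\pi\lesssim\alpha^l+(H\sqrt{t/u})^{1-\eta}$ for $l\ge1$ and $0<\eta<1$.
\end{enumerate}
\end{proposition}

\emph{Proof:} Put $b=d_0v$ and $\nu=\pi^{y_0}_{u,T}$. Then $\langle J^{y_0}_{u,T}b,b\rangle\le1/4$, and in particular $|b|^2\le T$. We have
$$ \int e^{-D_bV_u/2}d\nu\ge\int\sqrt{\nu(z+b)\nu(z-b)}\,dz\ge1-2\|\partial_b\sqrt\nu\|_2^2\ge\frac78. $$
Apply Lemma \ref{lem_PL} with $h=b$ and integrate over $z$ with respect to $\nu$. This gives $\int e^{-\Gamma/2}d\pi^{y_0}_{t,T}\ge7/8$. Hence $\mathcal A=\{\Gamma<1\}$ has $\pi^{y_0}_{t,T}$-measure at least $1/2$.

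The measures $\pi^y_{t,T}$ are exponential tilts of one another, with covariance at most $(T-t)I$. Therefore $\int(\pi^{y_0}_{t,T}/\pi)^2d\pi\le\exp(|y-y_0|^2/(T-t))$. By Cauchy--Schwarz, $\pi(\mathcal A)\ge e^{-CH}$. For $x\in\mathcal A$ there is $w$ with $|w-v|\le\alpha$ and $D_{d_0w}V_t(x)\le1$. Since $|d_0w|\le2\sqrt T$, we get $\psi(d_0,x)\ge c$. This proves (i) for $d=d_0$. By Pr\'ekopa's theorem $d\mapsto\int F(d,x)dx$ is log-concave, and it equals one at $d=0$. This proves (i) in general.

Take $d=\sqrt t/\alpha$. By (i), $\psi(d,\cdot)\ge1/e$ outside a set of measure $CH\sqrt{t/u}$. At such points (\ref{turn}) gives $D_hW\le2$, which is (ii). For (iii), use (\ref{score}) on $\{D_hW\le2\}$, and use H\"older's inequality and (\ref{trivial}) on the complement. \hfill$\square$

\medskip
The function $\ell$ in the next lemma plays the role of the length of a chord.

\begin{lemma} \label{lem_length}
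Let $\pi=e^{-W}$ be a smooth positive probability density. Let $F>0$ be log-concave on $[0,\infty)\times\RR^n$, with $F\le\pi=F(0,\cdot)$. Put $\psi=F/\pi$ and $\ell(x)=\int_0^{d_0}\psi(a,x)\,da$. Then for $d>0$:
\begin{enumerate}
\item[(i)] $\displaystyle\frac{1-\psi(d,\cdot)}d\le\frac C{\ell+d}$.
\item[(ii)] $\displaystyle\frac c{\ell+d}\le\frac1{d_0}+\sum_a\frac{1-\psi(a,\cdot)}a$, where $a$ runs over the powers of two in $[d,d_0]$.
\item[(iii)] $|\partial_h\log\ell|\le D_hW+2$ almost everywhere, for all $h$.
\item[(iv)] Suppose that $I/2\le\nabla^2W\le I/\sigma$ with $\sigma\le1$, and that $\int F(d_0,\cdot)\ge c$. Then $\pi\{\ell<c'd_0\sqrt\sigma H^{-3/2}\}\le e^{-H}$ for all $H\ge1$, where $c'$ depends only on $c$.
\end{enumerate}
\end{lemma}

\emph{Proof:} For fixed $x$, the function $\psi(\cdot,x)$ is log-concave, non-increasing and equal to one at zero. If $\psi(d,x)=e^{-\kappa}$, then $\ell(x)\le d+d/\kappa$. This gives (i). For (ii), take a power of two $a$ between $4(\ell+d)$ and $8(\ell+d)$. Either $a>d_0$, or $\psi(a,x)\le\ell/a\le1/4$.

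For (iii), note that $\pi\ell$ is log-concave, and that
$$ F(a/2,x+h/2)\ge\sqrt{F(a,x)\pi(x+h)}\ge\psi(a,x)\sqrt{\pi(x)\pi(x+h)}. $$
Integration in $a$ gives $(\pi\ell)(x+h/2)\ge\frac12\ell(x)\sqrt{\pi(x)\pi(x+h)}$. By concavity, $\partial_h\log(\pi\ell)(x)\ge-2\log2-W(x+h)+W(x)$. Hence $\partial_h\log\ell\ge-2-D_hW$. The same holds for $-h$.

For (iv), let $\mathcal A$ be any set with $\pi(\mathcal A)>e^{-H}$. The set $\mathcal B=\{\psi(d_0,\cdot)\ge c/2\}$ has measure at least $c/2$. Let $(x_0,x_1)$ be the optimal quadratic coupling of the normalized restrictions of $\pi$ to $\mathcal A$ and to $\mathcal B$. Both have relative entropy at most $CH$ with respect to $\pi$, so $\EE|x_0-x_1|^2\le CH$ by Talagrand's inequality. Let $\epsilon=\sqrt{\sigma/H}$, $x_\epsilon=(1-\epsilon)x_0+\epsilon x_1$ and
$$ \delta=(1-\epsilon)W(x_0)+\epsilon W(x_1)-W(x_\epsilon)\ge0. $$
By the displacement convexity of entropy \cite{Mc}, the relative entropy of the law of $x_\epsilon$ is at most $CH-\EE\delta$. It is non-negative, so $\EE\delta\le CH$. Fix a pair with $|x_0-x_1|^2+\delta\le CH$. Then
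$$ F(\epsilon d_0,x_\epsilon)\ge\pi(x_0)^{1-\epsilon}F(d_0,x_1)^\epsilon\ge e^{-CH}\pi(x_\epsilon). $$
Thus $\psi(a,x_\epsilon)\ge1/e$ for $a\le\epsilon d_0/(CH)$, and $\ell(x_\epsilon)\ge c\epsilon d_0/H$. By (iii), $\log\ell$ is $3/\sqrt\sigma$-Lipschitz, while $|x_0-x_\epsilon|\le C\sqrt\sigma$. So $\mathcal A$ contains a point where $\ell\ge c'd_0\sqrt\sigma H^{-3/2}$. \hfill$\square$

\section{Building a subspace in each window} \label{sec_proj}

For $0<T<1/2$, let $\Pi_y$ be the spectral projection of the matrix $T^{10}J^y_{T^{10},T}$ associated with the interval $[0,\sqrt T]$. The following proposition is the only place where Theorem \ref{KLS} is used. The vector field in its proof is the usual Stein kernel obtained from the Poisson equation, as in \cite{CFP}.

\begin{proposition} \label{prop_proj}
If $T\le c$, then for every unit vector $\theta$,
$$ \PP\big(|\Pi_{Y_T}\theta|<c\big)\le C\exp(-c/\sqrt T). $$
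\end{proposition}

\emph{Proof:} Let $u=T^2$ and $L=\Delta-\langle\nabla V_u,\nabla\rangle$. The space $L(C_c^\infty)$ is dense among the functions of mean zero in $L^2(p_u)$ \cite[Lemma 3]{CFM}. Choose $\phi\in C_c^\infty$ with $\|L\phi+\langle\theta,\cdot\rangle\|_{L^2(p_u)}\le1/4$, and put $w=\nabla\phi$. Integration by parts, Bochner's formula and Theorem \ref{KLS} give, respectively,
$$ \int\langle w,\theta\rangle p_u\ge\frac34,\qquad
\int\big(|\nabla w|^2+\langle\nabla^2V_u\,w,w\rangle\big)p_u\le4,\qquad\int|w|^2p_u\le C. $$
Let $v(y)=\int w\,d\pi^y_{u,T}$. Since $\nabla^2V_u\le I/u$,
$$ u\langle J^y_{u,T}v(y),v(y)\rangle\le2\int\big(u\langle\nabla^2V_u\,w,w\rangle+|w-v(y)|^2\big)d\pi^y_{u,T}+\frac{2u}T|v(y)|^2. $$
By the Poincar\'e inequality for $\pi^y_{u,T}$, the mean of the right-hand side with respect to $p_T$ is at most $CT$. Also $\EE\langle v(Y_T),\theta\rangle\ge3/4$ and $\EE|v(Y_T)|^2\le C$. Divide $v$ by a universal constant and apply the Paley--Zygmund and Markov inequalities. We obtain a set $\mathcal G$ with $p_T(\mathcal G)\ge c$ such that every $y_0\in\mathcal G$ has a vector $v$ with
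$$ |v|\le1,\qquad\langle v,\theta\rangle\ge c,\qquad u\langle J^{y_0}_{u,T}v,v\rangle\le CT. $$

Theorem \ref{KLS} implies exponential concentration for $p_T$. Thus, outside a set of $p_T$-measure $C\exp(-c/\sqrt T)$, every $y$ is within distance $T^{-1/2}$ of some $y_0\in\mathcal G$. Apply Proposition \ref{prop_prop}(iii) with $t=T^{10}$, $\alpha=C\sqrt T$, $H\le2T^{-2}$, $l=2$ and $\eta=1/2$. It gives $T^{10}\langle J^y_{T^{10},T}v,v\rangle\le CT$. Hence $|v-\Pi_yv|^2\le C\sqrt T$, and $|\Pi_y\theta|\ge\langle\theta,\Pi_yv\rangle\ge c/2$ when $T$ is small. \hfill$\square$

\medskip
We fix parameters for the next two sections. Let $0<\eta<1/100$. Let $t>0$ be small, in terms of $\eta$ and the other exponents only. Put
$$ T=t^\eta,\qquad\alpha=2T^{1/4},\qquad d_0=T^5/\alpha,\qquad k=\lceil2/\eta\rceil, $$
so that $\alpha^k\lesssim\sqrt t$. From now on $y=Y_T$ and $\Pi=\Pi_y$. In expressions like $t^{-C\eta}$ the constant $C$ is universal. By Proposition \ref{prop_proj}, for all $a>0$ and $\xi\in\RR^n$,
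\begin{equation}
\EE e^{-a|\Pi\xi|^2}\le e^{-ca|\xi|^2}+Ce^{-c/\sqrt T}. \label{nondeg}
\end{equation}
The last term is smaller than any fixed power of $t$.

Let $v$ be in the unit ball of the range of $\Pi$. Let $t\le r\le T^{10}/2$ and $\pi=e^{-W}=\pi^y_{r,T}$. Proposition \ref{prop_prop} applies with $u=T^{10}$ and $y_0=y$. For every value of $y$ it gives
\begin{equation}
\int\psi(d_0,\cdot)\,d\pi\ge c,\qquad\int(1-\psi(d,\cdot))\,d\pi\le CT^{-5}d\quad(d\le d_0). \label{mass}
\end{equation}
With $h=\sqrt r\,v/(2\alpha)$ and $l\ge k$, it also gives
\begin{equation}
\int\Big(|\sqrt r\,\partial_vW|+\min\{1,\alpha(1+D_hW)\}\Big)^ld\pi\lesssim\sqrt r\,t^{-6\eta}. \label{rare}
\end{equation}
The minimum appears for the following reason. For \emph{any} function $\ell$ as in Lemma \ref{lem_length} with this density $\pi$, part (iii) of that lemma shows that
\begin{equation}
\sqrt r\,|\nabla\log\ell|\le C,\qquad\sqrt r\,|\partial_v\log\ell|\le C\min\{1,\alpha(1+D_hW)\}. \label{logl}
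\end{equation}

\section{A maximal inequality for boundary layers} \label{sec_layer}

We need a few more parameters:
$$ \varepsilon=\frac\eta{8k},\qquad u=t^{1-\varepsilon},\qquad\tau=u-t,\qquad k_1=\lceil1/\varepsilon\rceil,\qquad s_0=t^{1-\eta/(4k_1)}. $$
Thus $t\ll s_0\ll u\ll T^{10}$. Write $Y=Y_t$ and $Z=Y_u$, and let $\bar Y=\EE[Y|Z]$. Given $(y,Z)$, the law of $Y$ is $\pi^Z_{t,u}$.

A random vector $X'$ is \emph{admissible} if
$$ X'=\bar Y+L(Y-\bar Y)+G, $$
where $L$ is a symmetric matrix depending on $(y,Z)$ with $\|L-I\|_{op}\le s_0/\tau$, and where, given $(y,Z)$, the vector $G$ is a centered Gaussian independent of $Y$ whose covariance is $\lesssim s_0I$.

For a unit vector $\theta$, let $\psi_\theta$ be the function (\ref{psi}) associated with $\pi^y_{u,T}$, with the vector $\Pi\theta$ and with $\alpha$. The quantity $1-\psi_\theta(d,Z)$ is a smoothed indicator of the layer in which all chords of direction close to $\Pi\theta$ are shorter than $d$.

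\begin{theorem} \label{thm_layer}
Let $X'$ be admissible, $\sqrt t\le d\le d_0$ and $1<p<\infty$. Then
$$ \Big\|\sup_{|\theta|=1}\EE\big[(1-\psi_\theta(d,Z))\,|f(\cdot+X')|\big]\Big\|_p\lesssim d\,t^{-C\eta}\|f\|_p. $$
\end{theorem}

We argue by duality. Fix $q\ge2$. A \emph{system} $(X,w)$ consists of a random vector $X$ and finitely many random weights $w_i$ with $0\le w_i\le M\le C/t$ and $\EE w_i\lesssim t^{-6\eta}$. Given functions $\varphi_i\ge0$ with $\sum\varphi_i\le1$, put
$$ U(x)=\EE\sum_iw_i\varphi_i(x-X),\qquad A=\sum_i\int\varphi_i. $$
Let $\cN(X,w)$ be the least constant such that $\|U\|_q\le\cN(X,w)A^{1/q}$ for all such $\varphi_i$. It suffices to consider $\varphi_i\in C_c^\infty$, which justifies the integrations by parts below. The quantity $\cN$ is monotone and subadditive in $w$, and
\begin{equation}
\cN(X,w)\le M^{1-1/q}\max_i(\EE w_i)^{1/q}. \label{crude}
\end{equation}
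We write $N_\sigma$ for a vector with law $\gamma_\sigma$ that is independent of everything else. Our plan is to add more and more noise to $X$ without decreasing $\cN$ by much.

\begin{lemma} \label{lem_flow}
Let $U_s\ge0$, $0\le s\le1$, satisfy $\int U_s\le A'$ and $\partial_sU_s=\dv\Phi_s$. Assume that $|\nabla U_s||\Phi_s|\lesssim K^\beta U_s^{2-\beta}$, where $K\ge1$ and $0<\beta\le1$. Then $\|U_0\|_q\lesssim\|U_1\|_q+KA'^{1/q}$, and the same holds with $U_0$ and $U_1$ exchanged.
\end{lemma}

\emph{Proof:} Let $g(s)=\int U_s^q$ and $\vartheta=\beta/(q-1)$. Integration by parts and H\"older's inequality give
$$ |g'|\lesssim K^\beta\int U_s^{q-\beta}\le K^\beta g^{1-\vartheta}A'^{\vartheta}. $$
Hence $|g(0)^\vartheta-g(1)^\vartheta|\lesssim K^\beta A'^\vartheta$. \hfill$\square$

\medskip
We verify the hypothesis through the following form of H\"older's inequality. Since $\sum w_i\varphi_i\le M$, every random variable $S\ge0$ satisfies
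\begin{equation}
\EE\Big[S\sum w_i\varphi_i(x-X)\Big]\le U(x)^{1-1/l}(M\,\EE S^l)^{1/l}. \label{holder}
\end{equation}

\begin{lemma} \label{lem_disp}
Let $\kappa>0$. Suppose that $\|\langle X_1-X_0,e\rangle\|_l\lesssim t^\kappa\sqrt\sigma$ for all unit vectors $e$ and all $l$. Then $\cN(X_0+N_\sigma,w)\lesssim\cN(X_1+N_\sigma,w)+t^{-C\eta}$.
\end{lemma}

\emph{Proof:} Let $U_s$ correspond to $(1-s)X_0+sX_1+N_\sigma$. Then $\partial_sU_s=\dv\Phi_s$, where $\Phi_s$ is given by the same expectation as $U_s$ with the additional factor $X_0-X_1$. Likewise $\nabla U_s$ is given by this expectation with the factor $-N_\sigma/\sigma$. Pair each with a unit vector and apply (\ref{holder}). This yields $|\nabla U_s||\Phi_s|\lesssim t^\kappa M^{2/l}U_s^{2-2/l}$. For large $l$, Lemma \ref{lem_flow} applies with $K=1$. \hfill$\square$

\medskip
We say that a system is \emph{smooth at scale $r$ with exponent $l_0$} if the following holds. For each $y$-measurable vector $v$ with $|v|\le1$ there is a random variable $S(v)\ge0$ such that
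$$ \Big|\partial_v\,\EE\Big[\sum w_i\varphi_i(x-X)\,\Big|\,y\Big]\Big|\le r^{-1/2}\,\EE\Big[S(v)\sum w_i\varphi_i(x-X)\,\Big|\,y\Big] $$
for all $\varphi_i\geq 0$, which may depend on $y$. Moreover, for all fixed unit vectors $e$ and all $l$,
$$ \|S(e)\|_l\lesssim1,\qquad M\,\EE S(\Pi e)^{l_0}\lesssim t^{-C\eta}. $$
This property is preserved when independent noise is added to $X$.

\begin{lemma} \label{lem_smooth}
Suppose that $(X,w)$ is smooth at scale $r$ with exponent $l_0\ge2$, and let $\Lambda=t^{-\eta/(2l_0)}$. Then there is an integer $m\lesssim1$ such that
$$ \cN(X,w)\lesssim\max_{1\le j\le m}\cN(X+N_{j\Lambda r},w)+t^{-C\eta}. $$
\end{lemma}

\emph{Proof:} Let $U^y=\EE[\sum w_i\varphi_i(\cdot-X)|y]$ and $U_s=\EE P^\Pi_{s\Lambda^2r}U^y$. Then $\partial_sU_s=\dv\Phi_s$, where
$$ \langle\Phi_s,e\rangle=\tfrac12\Lambda^2r\,\EE\,\partial_{\Pi e}P^\Pi_{s\Lambda^2r}U^y. $$
Apply smoothness and (\ref{holder}) to the functions $P^\Pi_{s\Lambda^2r}\varphi_i$. We get
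$$ |\Phi_s|\lesssim\Lambda^2\sqrt r\,t^{-C\eta/l_0}U_s^{1-1/l_0},\qquad|\nabla U_s|\lesssim r^{-1/2}M^{1/l}U_s^{1-1/l}. $$
Take $l\ge l_0/\eta$. Lemma \ref{lem_flow} applies with $\beta=1/l_0+1/l$ and $K=t^{-C\eta}$. So $\|U_0\|_q$ and $\|U_1\|_q$ are comparable, up to an additive term $t^{-C\eta}A^{1/q}$. Replacing $\varphi_i$ by $P_a\varphi_i$, we see that the same is true of $\|P_aU_0\|_q$ and $\|P_aU_1\|_q$, for every $a>0$.

Let $E=(I-P_{\Lambda r})^mU_1$. Then $\|E\|_\infty\le2^mM$. Also $\|U^y\|_2^2\le M^2A$. By Plancherel's theorem, Cauchy--Schwarz and (\ref{nondeg}),
$$ \|E\|_2^2\le M^2A\,\sup_\xi\ \min\{1,\Lambda r|\xi|^2\}^{2m}\,\EE e^{-\Lambda^2r|\Pi\xi|^2}\lesssim M^2A\,\Lambda^{-2m}. $$
Hence $\|E\|_q^q\lesssim M^q\Lambda^{-2m}A\lesssim A$ for a suitable $m$. Finally, $U_1-E$ is a linear combination of the functions $P_{j\Lambda r}U_1$, $1\le j\le m$. \hfill$\square$

\medskip
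\emph{Proof of Theorem \ref{thm_layer}:} Fix finitely many unit vectors $\theta_i$ and put $w^d_i=(1-\psi_{\theta_i}(d,Z))/d$. By (\ref{mass}) these are legitimate weights when $t\le d\le d_0$. We claim that for $d\ge\sqrt t$ and every $q\ge2$,
\begin{equation}
\cN(X',w^d)\lesssim t^{-C\eta}. \label{claim}
\end{equation}
This suffices. Indeed, let $\Omega$ be a set of finite measure on which $\max_i\EE[w^d_i|f(\cdot+X')|]>a$, and let $\varphi_i$ be the indicators of the corresponding partition of $\Omega$. Then $a|\Omega|\le\int|f|U\le\|f\|_{q'}\cN(X',w^d)|\Omega|^{1/q}$. This is a weak type $(q',q')$ estimate. The bound on $L^\infty$ is (\ref{mass}). Now interpolate, and pass to a dense set of vectors $\theta$.

We shall use the Brownian bridge representation
$$ Z=y+\frac{T-u}{T-t}(Y-y)+\Xi, $$
where $\Xi$ is a centered Gaussian vector independent of $(Y,y)$, with covariance $\tau\frac{T-u}{T-t}I$.

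\medskip
\emph{Step 1: From $X'$ to $Y$.} Condition on $(y,Z)$ and integrate by parts in $Y$. This shows that for $(X',w^d)$ at scale $t$ we may take $S(v)=\sqrt t\,|\partial_{L^{-1}v}W^Z_{t,u}(Y)|$. By (\ref{trivial}) all its moments are bounded, and replacing $L^{-1}v$ by $v$ changes it by $\lesssim s_0/\tau\lesssim t^{\varepsilon/2}$ in each $L^l$. Furthermore,
$$ \nabla W^Z_{t,u}(Y)=\nabla W^y_{t,T}(Y)-\Xi/\tau, $$
and $\sqrt t\,\langle\Xi,v\rangle/\tau$ is also $\lesssim t^{\varepsilon/2}$ in each $L^l$. So (\ref{rare}) gives $\EE S(\Pi e)^{k_1}\lesssim t^{1/2-6\eta}$. Since $M\le t^{-1/2}$, the system is smooth with exponent $k_1$.

Lemma \ref{lem_smooth} adds noise of variance $\sigma_1\approx t^{1-\eta/(2k_1)}$. Each linear functional of norm one of $X'-Y$ is $\lesssim\sqrt{s_0}$ in $L^l$, and $s_0/\sigma_1$ is at most a positive power of $t$. By Lemma \ref{lem_disp}, it remains to bound $\cN(Y+N_{\sigma_1},w^d)$.

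\medskip
\emph{Step 2: From $Y$ to $Z$.} Let $\ell_i$ be the function of Lemma \ref{lem_length} associated with $\psi_{\theta_i}$. By part (i) of that lemma we may replace $w^d_i$ by $\tilde w_i=1/(\ell_i(Z)+d)$. By part (ii) and (\ref{mass}), these are legitimate weights. Condition on $y$ and integrate by parts, translating $Y$ and $Z$ together. For $(Y,\tilde w)$ at scale $t$ we may then take
$$ S(v)=\sqrt t\,\Big(|\partial_vW^y_{t,T}(Y)|+\frac{|\langle\Xi,v\rangle|}{T-u}+\max_i|\partial_v\log\ell_i(Z)|\Big). $$
By (\ref{trivial}) and (\ref{logl}) its moments are bounded. By (\ref{logl}) and by (\ref{rare}) with $r=t$ and $r=u$, we have $\EE S(\Pi e)^k\lesssim\sqrt u\,t^{-6\eta}$. So the system is smooth with exponent $k$.

Let $\Lambda=t^{-\eta/(2k)}$. Lemma \ref{lem_smooth} raises the variance of the noise to some $\sigma_2\approx\Lambda t$. Since $u/\sigma_2$ is at most a positive power of $t$, Lemma \ref{lem_disp} allows us to replace $Y$ by $Z$. Define
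$$ \cN(\sigma)=\sup_{t\le a\le d_0}\cN(Z+N_\sigma,w^a)\qquad(u\le\sigma\le T^{10}/4). $$
By Lemma \ref{lem_length}(ii), $\cN(Z+N_{\sigma_2},\tilde w)\lesssim\log(1/t)\,\cN(\sigma_2)+t^{-C\eta}$.

\medskip
\emph{Step 3: Induction on scales.} Let $\zeta=Z+N_\sigma$. Given $y$, its density is $\pi_\sigma=\pi^y_{u,T}*\gamma_\sigma$. Convolve the function $F=\pi^y_{u,T}\psi_{\theta_i}$ with $\gamma_\sigma$ in the space variable. The result is again jointly log-concave, and its ratio to $\pi_\sigma$ is $\EE[\psi_{\theta_i}(a,Z)|\zeta,y]$. Let $\ell_i$ now denote the associated function of Lemma \ref{lem_length}, and put $d_1=\sqrt\sigma\,T^6$. We may replace the weights by their conditional expectations given $(\zeta,y)$, and
$$ \EE[w^a_i|\zeta,y]\le\frac C{\ell_i(\zeta)+d_1}+\frac1t\,1_{\{\ell_i(\zeta)<d_1\}}. $$
By Lemma \ref{lem_length}(iv) with $H=q\log(1/t)$, the last event has probability at most $t^q$. By (\ref{crude}), its contribution to $\cN(\sigma)$ is at most one. If $\sigma\ge T^{11}$ then $1/d_1\le T^{-12}$, and hence $\cN(\sigma)\lesssim t^{-C\eta}$.

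Suppose that $\sigma<T^{11}$. Completing the square shows that $\pi_\sigma$ is the image of $\pi^y_{r,T}$ under the homothety with center $y$ and ratio $1+\sigma/(T-u)\in[1,2]$, where
$$ r=u+\frac{\sigma(T-u)}{T-u+\sigma}\in[\sigma/2,2\sigma]. $$
So (\ref{trivial}), (\ref{rare}) and (\ref{logl}) apply to $\pi_\sigma$ at scale $\sigma$. The system with vector $\zeta$ and weights $1/(\ell_i(\zeta)+d_1)$ has $M\le1/d_1$, and we may take
$$ S(v)=\sqrt\sigma\,\big(|\partial_v\log\pi_\sigma(\zeta)|+\max_i|\partial_v\log\ell_i(\zeta)|\big). $$
Then $M\,\EE S(\Pi e)^k\lesssim T^{-6}t^{-6\eta}$, so the system is smooth at scale $\sigma$ with exponent $k$. Apply Lemma \ref{lem_smooth}, and then Lemma \ref{lem_length}(ii) to return to the weights $w^a$. We obtain
$$ \cN(\sigma)\lesssim\log(1/t)\max_{1\le j\le m}\cN\big((1+j\Lambda)\sigma\big)+t^{-C\eta}. $$
After at most $2k/\eta$ iterations the scale exceeds $T^{11}$. The logarithmic factors are absorbed by $t^{-\eta}$, and (\ref{claim}) follows. \hfill$\square$

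\section{Proof of the smoothing theorem} \label{sec_proof}

We need two auxiliary facts. Write the derivatives of the heat kernel in terms of Hermite polynomials, whose $L^{p'}$ and $L^2$ norms are equivalent in each degree. This gives the pointwise bound $|t^{m/2}\nabla^mP_tf|\lesssim(P_t|f|^p)^{1/p}$. Hence, by duality, for $1<p<\infty$ and tensor fields $\Phi$,
\begin{equation}
\|t^{m/2}\nabla^mP_tf\|_p\lesssim\|f\|_p,\qquad\|t^{m/2}\,{\rm div}^mP_t\Phi\|_p\lesssim\|\Phi\|_p. \label{heat}
\end{equation}
The same holds for the heat semigroup in a subspace.

The second fact reduces tensors to vectors. The device is familiar from the theory of the joint spectral radius, see e.g.\ \cite{BN}.

\begin{lemma} \label{lem_tensor}
Let $\nu$ be a finite positive measure on a bounded set of symmetric matrices $\Theta$. Then
$$ \Big\|\int\Theta^{\otimes k}d\nu\Big\|_{op}\le\sup_{|\theta|=1}\int|\Theta\theta|^kd\nu. $$
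\end{lemma}

\emph{Proof:} Denote the two sides by $a$ and $b$. The operator on the left is symmetric, so for every $j$,
$$ a^j\le\int\|\Theta_j\cdots\Theta_1\|_{op}^k\,d\nu^{\otimes j}\le n^k\sum_{i=1}^n\int|\Theta_j\cdots\Theta_1e_i|^kd\nu^{\otimes j}\le n^{k+1}b^j. $$
Take $j$-th roots and let $j\to\infty$. \hfill$\square$

\begin{proposition} \label{prop_band}
Let $2<q<\infty$. There is an integer $m_0$, depending only on $q$ and $\eta$, such that for small $t$,
$$ \|(-t\Delta)^{m_0}P_{4t}(\mu*f)\|_q\lesssim t^{1/2-C\eta}\|f\|_q. $$
\end{proposition}

\emph{Proof:} Let $f_1=(-t\Delta)^{m_0}P_tf$ and $g=P_{2t}f_1$. By (\ref{heat}), $\|f_1\|_q\lesssim\|f\|_q$. We must estimate the function $\EE g(x-Y)$. Choose an integer $m\ge4k_1$ so large that $(t/s_0)^{(m-2k)/2-1}\le t$, and put $s_1=t^{1-\eta/m}\le s_0$.

\medskip
\emph{Step 1: Frequencies visible in the range of $\Pi$.} Inside the expectation we replace $g$ by $(I-P^\Pi_{s_1})^mg$. The error is a convolution operator acting on $f$. It is bounded on $L^{2q}$, and by (\ref{nondeg}) its multiplier is
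$$ \lesssim(t|\xi|^2)^{m_0}e^{-t|\xi|^2/2}\,\EE e^{-s_1|\Pi\xi|^2/2}\lesssim(t/s_1)^{m_0}. $$
By interpolation its norm on $L^q$ is $\lesssim t$ if $m_0$ is large.

Let $\Delta_\Pi=\dv\Pi\nabla$. The operator $(I-P^\Pi_{s_1})^m$ equals $2^{-m}t^{-\eta}(-t\Delta_\Pi)^m$ times an average of operators $P^\Pi_{s'}$ with $s'\le ms_1$. We fix such an $s'$. It remains to bound
\begin{equation}
\EE\,g_y(x-Y),\qquad\text{where }g_y=(t\Delta_\Pi)^mP^\Pi_{s'}g. \label{goal}
\end{equation}

\emph{Step 2: Making the conditional measure Gaussian.} Let $S=\nabla V_t(Y)-\EE[\nabla V_t(Y)|Z]$. Then
\begin{equation}
\nabla W^Z_{t,u}(Y)=S+(Y-\bar Y)/\tau. \label{split}
\end{equation}
The matrix $\Sigma=t\,\EE[S\otimes S|Z]$ satisfies $\Sigma\le CI$, by (\ref{trivial}) and (\ref{split}). Let $b_j=2^j\sqrt t$ for $0\le j\le J$, where $J$ is the first index with $b_J^2\ge C$. Let $E_0$ be the spectral projection of $\Sigma$ for $[0,b_0^2]$, and let $E_j$ be the one for $(b_{j-1}^2,b_j^2]$. Put
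$$ R_j=E_0+\dots+E_{j-1},\qquad Q_j=I-R_j. $$

Given $Z$, consider the Ornstein--Uhlenbeck process with generator $\frac12\Delta-\frac1{2\tau}\langle x-\bar Y,\nabla\rangle$ started at $Y$. Let $Y^{j,s}$ be obtained by running it for time $s_0$ in the range of $R_j$, for time $s\le s_0$ in the range of $E_j$, and not at all in the remaining directions. Then $Y^{0,0}=Y$, and $Y^{j,s_0}$ has the same conditional law as $Y^{j+1,0}$. Integration by parts in $Y$ and (\ref{split}) give
$$ \frac d{ds}\EE[g_y(x-Y^{j,s})|y,Z]=-\tfrac12e^{-s/(2\tau)}\dv\EE[E_jS\,g_y(x-Y^{j,s})|y,Z]. $$
Therefore (\ref{goal}) is the sum of $\EE g_y(x-Y^{J+1,0})$ and of $J+1$ further terms. Each of these is bounded by $s_0/t$ times an average over $s$ of the absolute value of
\begin{equation}
\sqrt t\,\dv\EE\big[\sqrt t\,E_jS\;g_y(x-Y^{j,s})\big]. \label{term}
\end{equation}
Fix $j$ and $s$, and write $R=R_j$, $Q=Q_j$. In the definition of $g_y$, expand
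$$ (t\Delta_\Pi)^m=(t\dv\Pi Q\nabla+t\dv\Pi R\nabla)^m $$
into $2^m$ products of commuting factors.

\medskip
\emph{Step 3: Products with fewer than $2k$ factors containing $Q$.} Condition on $(y,Z)$. The vector $Y^{j,s}$ contains an independent Gaussian summand whose covariance is at least $s_0R/2$. Distribute this noise and one copy of $P_t$ among the $m$ factors. By (\ref{heat}), a factor containing $R$ then has norm $\lesssim\sqrt{t/s_0}$ on $L^q$, and a factor containing $Q$ has norm $\lesssim1$. What remains of (\ref{term}), together with the other copy of $P_t$, is bounded on $L^q$. This follows from (\ref{heat}), Cauchy--Schwarz and $\Sigma\le CI$. By the choice of $m$, these products contribute $\lesssim t\|f\|_q$, even after multiplication by $s_0/t$. The same argument, with $R=I$, handles $\EE g_y(x-Y^{J+1,0})$.

\medskip
\emph{Step 4: Products with at least $2k$ factors containing $Q$.} Such a product equals $t^m\,{\rm div}^m\,\mathbf B\,\nabla^m$, where $\mathbf B=B_1\otimes\dots\otimes B_m$ and $\|B_i\|_{op}\le1$. The operators $\dv\Pi Q\nabla$ and $\dv Q\Pi\nabla$ coincide. We may therefore take $B_i=\Pi Q$ for $i\le k$ and $B_i=Q\Pi$ for $k<i\le2k$.

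Let $X'$ be $Y^{j,s}$ plus a conditionally independent Gaussian vector with covariance $s'\Pi$. It is admissible. The contribution of our product to (\ref{term}) is $t^{(m+1)/2}\,{\rm div}^{m+1}P_t\Phi$, where
$$ \Phi(x)=\EE\big[\sqrt t\,E_jS\otimes\mathbf B\Psi(x-X')\big],\qquad\Psi=t^{m/2}\nabla^mP_tf_1. $$
By (\ref{heat}) we have $\|\Psi\|_q\lesssim\|f\|_q$, and it suffices to bound $\|\Phi\|_q$.

Let $\Theta=\Pi Q\Pi$. Pair $\Phi(x)$ with a unit tensor, move $B_1,\dots,B_k$ onto that tensor, and apply Cauchy--Schwarz. Since $E_j\Sigma E_j\le b_j^2I$, we obtain
\begin{equation}
|\Phi(x)|^2\le b_j^2\,\|\EE\Theta^{\otimes k}\|_{op}\;\mathcal G(x),\qquad\mathcal G(x)=\EE\big\langle\Theta^{\otimes k}\Psi(x-X'),\Psi(x-X')\big\rangle. \label{CS}
\end{equation}
In $\mathcal G$, the operator $\Theta^{\otimes k}$ acts on the indices $k+1,\dots,2k$. For $h\ge0$, Lemma \ref{lem_tensor} gives
\begin{equation}
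\int\mathcal Gh\le\int|\Psi|^2\,\mathcal Mh,\qquad\mathcal Mh(x)=\sup_{|\theta|=1}\EE\big[|\Theta\theta|^kh(x+X')\big]. \label{dual}
\end{equation}
By the same lemma, $\|\EE\Theta^{\otimes k}\|_{op}$ is at most the norm of $\mathcal M$ on $L^\infty$.

Put $d=C_0\,u/(\alpha b_j\sqrt t)$, with $C_0$ a large universal constant. Note that $d\ge\sqrt t$. We claim that
\begin{equation}
\|\mathcal M\|_{L^p\to L^p}\lesssim d\,t^{-C\eta}\qquad(1<p\le\infty). \label{Mbound}
\end{equation}
If $d>d_0$, then $|\Theta\theta|\le1\le d/d_0$ and the claim is clear. This covers $j=0$. Let $d\le d_0$, and suppose that $\psi_\theta(d,Z)\ge1/e$. Then there is $w$ with $|w-\Pi\theta|\le\alpha$ and $D_{dw}V_u(Z)\le2$. By Lemma \ref{lem_var},
$$ |Qw|^2\le\frac{\langle\Sigma w,w\rangle}{b_{j-1}^2}\le\frac{Cu^2}{t\,d^2b_j^2}\le\alpha^2, $$
and so $|\Theta\theta|\le2\alpha$. In all cases, then,
$$ |\Theta\theta|^k\lesssim\sqrt t+(1-\psi_\theta(d,Z)). $$
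Now (\ref{Mbound}) follows from Theorem \ref{thm_layer} and (\ref{mass}).

By (\ref{dual}) and (\ref{Mbound}), $\|\mathcal G\|_{q/2}\lesssim d\,t^{-C\eta}\|\Psi\|_q^2$. Then (\ref{CS}) yields
$$ \|\Phi\|_q\lesssim b_jd\,t^{-C\eta}\|f\|_q\lesssim t^{1/2-C\eta}\|f\|_q. $$
The factors $s_0/t$ and $J+1$ are $\lesssim t^{-\eta}$, and the proposition is proved. \hfill$\square$

\medskip
\emph{Proof of Theorem \ref{thm_main}:} The reflection of $\mu$ is also isotropic and log-concave. So by duality and interpolation, Proposition \ref{prop_band} holds in $L^p$ for all $1<p<\infty$. Choose $\eta$ so that $s'=1-2C\eta>s$. For $t$ bounded away from zero we use (\ref{heat}). Thus the operator $T_tf=(-t\Delta)^{m_0}P_{4t}(\mu*f)$ has norm $\lesssim\min\{t^{s'/2},1\}$ on $L^p$, for all $t>0$. With constants $a_1,a_2$ depending only on $s$ and $m_0$,
$$ (-\Delta)^{s/2}(\mu*f)=a_1\int_0^\infty t^{-s/2}\,T_tf\,\frac{dt}t,\qquad\mu*f=a_2\int_0^\infty P_rT_rf\,\frac{dr}r. $$
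The first formula gives (\ref{main}). The second gives the other assertion, because $(I-P_t)P_r$ has norm $\lesssim\min\{1,t/r\}$ by (\ref{heat}). \hfill$\square$

\section{Consequences of the theorem} \label{sec_cons}

The passage from smoothing to jump inequalities follows the scheme of \cite{BMSW,MSZ2}, and uses the bootstrap of \cite{NSW,C}. We include the details. All statements in this section are linearly invariant, so we may assume that $\mu$ is isotropic. As in \cite{Bo1}, we have (\ref{decay}) and
\begin{equation}
|\hat\mu(\xi)-1|\le C|\xi|,\qquad|\langle\xi,\nabla\hat\mu(\xi)\rangle|\le C\min\{1,|\xi|\},\qquad|\partial_r^j\hat\mu(r\xi)|\lesssim|\xi|^j. \label{fourier}
\end{equation}
Indeed, a one-dimensional isotropic log-concave density $\rho$ has bounded moments, and both $\rho(x)$ and $x\rho(x)$ have bounded variation.

\begin{corollary} \label{cor_holder}
Let $\mu$ be centered and log-concave, $1<p<\infty$ and $0<s<1$. Then $\|A_{r(1+h)}f-A_rf\|_p\lesssim h^s\|f\|_p$ for all $r>0$ and $0<h\le1$.
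\end{corollary}

\emph{Proof:} We may take $r=1$. Write $\mu=\sum_{j\ge0}\nu_j$, where $\nu_0=\mu*\gamma_1$ and $\nu_j=\mu*(\gamma_{4^{-j}}-\gamma_{4^{1-j}})$. Let $F_j(r)$ be convolution with the $r$-dilate of $\nu_j$. By Theorem \ref{thm_main} it has norm $\lesssim2^{-js}$ on $L^p$. By (\ref{fourier}), the $l$-th derivative in $r\in[1,2]$ of its multiplier is $\lesssim2^{jl}$.

Fix a small $\kappa>0$ and a large integer $l$, and put $h_j=2^{-j}h^\kappa/l$. If $h\le h_j$, then Lagrange interpolation at the nodes $1+ih_j$, $0\le i<l$, gives
$$ F_j(1+h)-F_j(1)=\sum_ic_iF_j(1+ih_j)+E,\qquad\sum|c_i|\lesssim h/h_j. $$
The operator $E$ has norm $\lesssim1$ on $L^1$ and on $L^\infty$, and norm $\lesssim h^{\kappa l}$ on $L^2$. So its norm on $L^p$ is $\lesssim h$ when $l$ is large. For these $j$ the difference thus has norm $\lesssim2^{j(1-s)}h^{1-\kappa}$. For the other $j$ we use the bound $2^{-js}$. The sum is $\lesssim h^{s(1-\kappa)}$, and $s<1$ and $\kappa>0$ were arbitrary. \hfill$\square$

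\medskip
\emph{Proof of Theorem \ref{thm_jump}:} We use two known dimension-free facts about the heat semigroup, for $1<p<\infty$. First, the sequence $(P_{4^k}f)_{k\in\mathbb Z}$ satisfies the maximal, jump and $\rho$-variation inequalities \cite{St,MSZ1}. Second, $\|(\sum_k|\Delta_kf|^2)^{1/2}\|_p\lesssim\|f\|_p$, where $\Delta_k=P_{4^k}-P_{4^{k+1}}$ \cite{St}.

For $l\ge1$ and $0\le m<2^{l-1}$ put
$$ D_{k,l,m}=A_{2^k(1+2^{1-l}(m+1))}-A_{2^k(1+2^{1-l}m)}. $$
For $l=0$ take only $m=0$ and $D_{k,0,0}=A_{2^k}-P_{4^k}$. Let $\mathcal S_lf=(\sum_{k,m}|D_{k,l,m}f|^2)^{1/2}$. Consider the function of $r$ that equals $A_rf-P_{4^k}f$ on $[2^k,2^{k+1})$. By the Rademacher--Menshov dyadic decomposition of intervals, both its supremum and its $2$-variation are at most $C\sum_l\mathcal S_lf$. Since $\lambda J_\lambda^{1/2}\le V_2$, it suffices to prove that for some $\kappa=\kappa(p)>0$,
\begin{equation}
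\|\mathcal S_lf\|_p\lesssim2^{-\kappa l}\|f\|_p. \label{square}
\end{equation}
Note that (\ref{square}) for a given $p$ implies that $f\mapsto\sup_r|A_rf|$ is bounded on $L^p$.

We have $\mathcal S_lf\le\sum_{i\in\mathbb Z}\mathcal S_{l,i}f$, where $\mathcal S_{l,i}f=(\sum_{k,m}|D_{k,l,m}\Delta_{k+i}f|^2)^{1/2}$. By (\ref{decay}) and (\ref{fourier}), the $\ell^2$-norm over $m$ of the multipliers of $D_{0,l,m}$ is at most $C2^{-l/4}\min\{|\xi|,1/|\xi|\}^{1/4}$. Hence
$$ \|\mathcal S_{l,i}f\|_2\le C2^{-(l+|i|)/4}\|f\|_2, $$
which proves (\ref{square}) for $p=2$. Suppose that for some $p\ne2$, uniformly in $l$,
\begin{equation}
\Big\|\Big(\sum_{k,m}|D_{k,l,m}g_k|^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum_k|g_k|^2\Big)^{1/2}\Big\|_p. \label{vector}
\end{equation}
Then $\mathcal S_{l,i}$ is uniformly bounded on $L^p$. By interpolation, (\ref{square}) holds for all exponents strictly between $p$ and $2$.

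Assume (\ref{square}) for some $p_1\in(1,2]$. The map $(g_k)\mapsto(D_{k,l,m}g_k)$ is bounded on $L^{p_1}(\ell^\infty)$, by the maximal inequality. For any $p_0\in(1,2)$ it is bounded on $L^{p_0}(\ell^{p_0})$, by Corollary \ref{cor_holder} with $s=1/p_0$. Interpolation gives (\ref{vector}) for $1/p=1/2+(1-p_0/2)/p_1$. Letting $p_0\to1$, we obtain (\ref{square}) whenever $1/2\le1/p<1/2+1/(2p_1)$. Starting from $p_1=2$ and iterating, we cover all $p\in(1,2]$.

Finally let $p>2$, and fix $m$. The map $(g_k)\mapsto(D_{k,l,m}g_k)$ has norm $\lesssim2^{-l/p'}$ on $L^p(\ell^p)$, by Corollary \ref{cor_holder}. It has norm $\lesssim1$ on $L^p(\ell^1)$, by duality with the maximal inequality in $L^{p'}$ for the reflected measure. Interpolating with weight $p'/2$ on the first bound, we find that its norm on $L^p(\ell^2)$ is $\lesssim2^{-l/2}$. Summation over $m$ by Minkowski's inequality gives (\ref{vector}). \hfill$\square$

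\medskip
\emph{Remark:} We do not know whether (\ref{main}) holds with $s=1$ when $1<p<\infty$ and $p\ne2$. Our argument loses a small power of $t$ in several places, and it gives no useful estimate for the growth of $C_{p,s}$ as $s\to1$.

\end{document}
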